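# Large deviations and bubbling for the two-dimensional stochastic harmonic map flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The small-noise asymptotics of the stochastic harmonic map flow from $\mathbb T^2$ to $S^2$ lead to an energy-critical skeleton equation whose solutions can lose and regain bubbles. We prove a full sample-path large deviations principle, for all finite-energy initial data and on arbitrary time intervals, as the intensity and the correlation length of the noise vanish. The rate function is not the Freidlin–Wentzell action. It contains two further terms: a kinetic cost for transporting collapsed bubbles, and a cost $16\pi$ for each bubble–antibubble pair that is nucleated. The main step is to show, at every path and with no restriction on its singular set, that this functional is the lower semicontinuous envelope of the action on regular paths.

## 1. Introduction

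Rare events of the stochastic harmonic map flow
$$
du^\varepsilon=\tau(u^\varepsilon)\,dt+\sqrt\varepsilon\,u^\varepsilon\times\circ\,dW^K,\qquad \tau(u)=\Delta u+|\nabla u|^2u,\qquad u^\varepsilon(0)=u_0,\tag{1.1}
$$
for maps from $\mathbb T^2$ to the unit sphere $S^2\subset\mathbb R^3$, are formally governed by the action
$$
A(u)=\frac12\int_0^T\!\!\int_{\mathbb T^2}|\partial_tu-\tau(u)|^2\,dx\,dt.\tag{1.2}
$$
Here $W^K$ is the projection of a cylindrical Wiener process on $L^2(\mathbb T^2;\mathbb R^3)$ onto the Fourier modes $|k|\le K$. The action is the least cost $\frac12\|g\|^2_{L^2}$ of a control in the skeleton equation
$$
\partial_tu=\tau(u)+u\times g,\qquad g\in L^2([0,T]\times\mathbb T^2;\mathbb R^3).\tag{1.3}
$$

Equation (1.1) is the overdamped Landau–Lifshitz–Gilbert equation for a ferromagnetic film at temperature of order $\varepsilon$. Kohn, Reznikoff, and Vanden-Eijnden [KRV05] raised the problem of large deviations for spatially nonuniform magnetizations, and Brzeźniak, Goldys, and Jegaraj [BGJ17] proved a large deviations principle in one dimension. To our knowledge, no such principle was known in two dimensions.

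The obstruction is that the energy $E(u)=\frac12\int|\nabla u|^2$ and the action are both scale invariant in two dimensions. A path of finite action can shrink a harmonic sphere to a point, and it can release one from a point. Weak solutions of (1.3) are therefore not unique, and the map $u$ does not record what happens to a bubble while it is collapsed.

We record it by two time-dependent sums of Dirac masses $n^+_t$ and $n^-_t$, the positions of the collapsed bubbles of each orientation. Let $e_\pm(u)$ be the holomorphic and antiholomorphic energy densities and $F_\pm(u)$ their fluxes (see (2.1) below). We require that
$$
\partial_t\big(e_\pm(u)+4\pi n^\pm\big)+\nabla\cdot\big(F_\pm(u)+4\pi V^\pm n^\pm\big)=-\tfrac12\,\partial_tu\cdot\tau(u)+4\pi\sigma,\tag{1.4}
$$
starting from $u_0$ with no collapsed bubbles. The fields $V^\pm$ are the velocities of the bubbles. The signed measure $\sigma$ is the same for both signs, and it turns out to be a finite integer combination of Dirac masses. Its positive part $\sigma_+$ counts nucleated pairs. The rate function is
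$$
I(u)=A(u)+\inf\Big\{2\pi\sum_\pm\int_0^T\!\!\int|V^\pm|^2\,dn^\pm_t\,dt+16\pi\,\sigma_+([0,T]\times\mathbb T^2)\ :\ (1.4)\text{ holds}\Big\}.\tag{1.5}
$$

**Theorem** (Theorem 7.4 below). *Let $u_0\in H^1(\mathbb T^2;S^2)$ and $T\in(0,\infty)$. Assume that $K(\varepsilon)\to\infty$ and $\varepsilon K(\varepsilon)^6\to0$ as $\varepsilon\to0$. Then the solutions of (1.1) satisfy a large deviations principle on $C([0,T];L^2)$ with speed $\varepsilon^{-1}$ and good rate function $I$.*

The upper bound involves all paths of finite action, while a change of measure gives the lower bound only at regular paths. The following deterministic result makes the two bounds match.

**Theorem** (Theorem 6.2 below). *The functional $I$ is the lower semicontinuous envelope in $C([0,T];L^2)$ of the action $A$, restricted to paths in $H^1(0,T;L^2)\cap L^2(0,T;H^2)$ that start from $u_0$.*

The additional terms in (1.5) cannot be dropped. If a bubble collapses at $(t_1,x_1)$ and a bubble of the same orientation emerges later at $(t_2,x_2)$, then (see Example 6.3 below)
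$$
I(u)=A(u)+\min\Big\{\frac{2\pi\operatorname{dist}(x_1,x_2)^2}{t_2-t_1},\ 16\pi\Big\}.\tag{1.6}
$$

The main difficulty is that finite action gives no bound on the number of singular times. It is therefore not enough to remove singularities one by one with a qualitatively small error. We show that the torque $u\times\Delta u$ is continuous in $H^{-1}$ through all singularities, and that it obeys a trace estimate that is linear in the cost (Lemma 3.1). This estimate can be summed over infinitely many excursions of the bubbles. It takes the place of a quantitative rigidity theorem for bubble trees.

We do not treat the gyromagnetic term of the Landau–Lifshitz–Gilbert equation, and we have not optimized the exponent $6$.

### 1.1. Comments on the literature

*Large deviations in micromagnetics* were studied for uniform magnetizations in [KRV05]. For the stochastic PDE on a one-dimensional domain we refer to [BGJ17], to Gussetti and Hocquet [GH21], and to the recent work on exit times of Brzeźniak, Gu, and Li [BGL26]. In these settings the skeleton equation is globally well posed, and the rate function is the Freidlin–Wentzell action.

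*The stochastic equation in two dimensions* was solved by Hocquet [Hoc18], whose solutions we use. See also Goldys, Jiao, and Melcher [GJM25]. The removal of the noise by a field of rotations is the Doss–Sussmann transformation, used for this class of equations by Goldys, Le, and Tran [GLT16].

*Bubbling for the harmonic map flow* goes back to Struwe [Str85], and blow-up was exhibited by Chang, Ding, and Ye [CDY92]. Non-uniqueness by reverse bubbling is due to Bertsch, Dal Passo, and van der Hout [BDH02] and Topping [Top02]. Corollary 4.4 is a version of the energy identity of Qing [Qin95] and Ding and Tian [DT95]. For the local balance of $e_\pm$ see Topping [Top97], and for parabolic defect measures see Lin and Wang [LW02]. Our use of $u\times\nabla u$ together with Wente's inequality follows Hélein [Hél90] and Freire [Fre95].

*Relaxed functionals with defects* appear in the static theory of Bethuel, Brezis, and Coron [BBC90], of which (1.5) is a parabolic analogue. The splitting into propagation and nucleation costs resembles the reduced Allen–Cahn action of Kohn, Otto, Reznikoff, and Vanden-Eijnden [KORV07].

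*Matching large deviations bounds through an envelope* is the scheme of Kipnis, Olla, and Varadhan [KOV89]. Fehrman and Gess [FG23] identified the envelope for an energy-critical scalar skeleton equation with $L^2$ controls, where it equals the action. Joint limits of small noise and small correlation length are treated there and by Hairer and Weber [HW15].

### 1.2. Overview

Section 2 defines extended paths and the rate function. Section 3 contains the estimates for the torque. In Section 4 we show how to collapse bubbles and how to restore them, and in Section 5 we approximate every extended path by paths with finitely many explicit singularities. Section 6 identifies the envelope, and Section 7 proves the large deviations principle.

## 2. The skeleton equation

In this section we explain the form of the rate function and define it precisely. We write $\|\cdot\|$ for the norm of $L^2(\mathbb T^2)$, where $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, and we set
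$$X=H^1(\mathbb T^2;S^2),\qquad \mathcal C=C([0,T];L^2(\mathbb T^2;\mathbb R^3)).$$
Smooth maps are dense in $X$ [SU83]. The datum $u_0\in X$ and the time $T$ are fixed.

### 2.1. Energy criticality

The scaling $u(t,x)\mapsto u(r^2t,rx)$ preserves $E$, $\iint|\partial_tu|^2$, and $\iint|\tau(u)|^2$. A harmonic map $\omega:\mathbb R^2\to S^2$ of degree $\pm1$ is conformal and has energy $4\pi$. Translating it with velocity $V$ therefore costs $\frac12\int|V\cdot\nabla\omega|^2=2\pi|V|^2$ per unit time, however small its scale.

Regular paths preserve the degree, so they can create bubbles only in pairs of opposite orientation. A pair has energy $8\pi$, and the reversed gradient flow costs twice the energy that it gains. This accounts for the constants in (1.5).

### 2.2. Local energy balance

We use two classes of paths.

- $\mathcal H(a,b)$ consists of the $X$-valued paths $u\in H^1(a,b;L^2)$ with $\sup_tE(u(t))<\infty$ and $\tau(u)\in L^2([a,b]\times\mathbb T^2)$.
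- $\mathcal W(a,b)$ consists of the $S^2$-valued paths in $H^1(a,b;L^2)\cap L^2(a,b;H^2)$. We call these paths *regular*.

Since $|\nabla u|^2=-u\cdot\Delta u$, we have $\mathcal W\subset\mathcal H\cap C([a,b];H^1)$. Smooth paths are dense in $\mathcal W$: one mollifies first in space and then in time, and projects to the sphere. The projection is well defined by the Poincaré inequality, because the range of the path is compact in $H^1$.

Define
$$
p_\pm(u)=\tfrac12(\partial_1u\mp u\times\partial_2u),\qquad e_\pm=|p_\pm|^2,\qquad F_\pm=-\big(\partial_tu\cdot p_\pm,\ \pm\,\partial_tu\cdot(u\times p_\pm)\big).\tag{2.1}
$$
Then $e_\pm=\frac14|\nabla u|^2\pm\frac12u\cdot(\partial_1u\times\partial_2u)$ and $|F_\pm|^2=|\partial_tu|^2e_\pm$. By differentiation for smooth paths, and then by density,
$$
\partial_te_\pm+\nabla\cdot F_\pm=-\tfrac12\,\partial_tu\cdot\tau(u)\qquad\text{for every }u\in\mathcal W.\tag{2.2}
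$$

For $v\in X$ we define the current and the torque by
$$j(v)=v\times\nabla v\in L^2,\qquad m(v)=\nabla\cdot j(v)\in H^{-1}.$$
We have $\nabla v=j(v)\times v$. Moreover $\tau(v)\in L^2$ if and only if $m(v)\in L^2$, and in this case $m=v\times\tau$ and $\tau=m\times v$. In particular, if $v_k\rightharpoonup v$ in $H^1$ and $\tau(v_k)$ is bounded in $L^2$, then $m(v_k)\to m(v)$ in $H^{-1}$ and $\tau(v_k)\rightharpoonup\tau(v)$ in $L^2$.

### 2.3. Extended paths

A *state* is a triple $z=(v,n^+,n^-)$, where $v\in X$ and $n^\pm$ are finite sums of unit Dirac masses, with repetitions allowed. The state is *smooth* if $v$ is smooth. We set
$$
\mu^\pm(z)=e_\pm(v)\,dx+4\pi n^\pm,\qquad N(z)=(n^++n^-)(\mathbb T^2),\qquad \mathcal E(z)=E(v)+4\pi N(z),
$$
and we equip the states with the distance
$$
d(z,z')=\|v-v'\|+\|m(v)-m(v')\|_{H^{-1}}+\sum_\pm\|\mu^\pm(z)-\mu^\pm(z')\|_{(C^1)^*}.
$$
The function $\mathcal E$ is continuous for $d$, and $E$ is weakly lower semicontinuous. Hence, if $d(z_k,z)\to0$,
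$$
N(z_k)\le N(z)\text{ for large }k,\quad\text{and }v_k\to v\text{ in }H^1\text{ if equality holds.}\tag{2.3}
$$

**Definition 2.1.** An *extended path* $z$ on $[a,b]$ consists of a path $u\in\mathcal H(a,b)$, a Borel family of states $z_t=(u(t),n_t^+,n_t^-)$ of bounded energy, an initial state $z_{a-}$ with map $u(a)$, fields $V^\pm\in L^2(dn_t^\pm\,dt;\mathbb R^2)$, and a finite signed measure $\sigma$ on $[a,b]\times\mathbb T^2$. We require, for both signs, every $t\in[a,b]$, and every $\phi\in C^1(\mathbb T^2)$, that
$$
\begin{aligned}
\int\phi\,d\big(\mu^\pm(z_t)-\mu^\pm(z_{a-})\big)={}&\int_a^t\!\!\int\big(\nabla\phi\cdot F_\pm-\tfrac12\phi\,\partial_tu\cdot\tau(u)\big)\,dx\,ds\\
&+4\pi\int_a^t\!\!\int\nabla\phi\cdot V^\pm\,dn_s^\pm\,ds+4\pi\int_{[a,t]\times\mathbb T^2}\phi\,d\sigma .
\end{aligned}\tag{2.4}
$$
We allow $a=b$. We write $\mathcal T(z)=2\pi\sum_\pm\iint|V^\pm|^2dn_t^\pm\,dt$ and
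$$
\begin{aligned}
\mathcal A(z)&=A(u)+\mathcal T(z)+16\pi\,\sigma_+([a,b]\times\mathbb T^2),\\
D(z)&=\frac12\int_a^b\big(\|\partial_tu\|^2+\|\tau(u)\|^2\big)dt+\mathcal T(z)+8\pi|\sigma|([a,b]\times\mathbb T^2),
\end{aligned}
$$
where $A$ is taken over $[a,b]$. The contribution to $D(z)$ of a set of times $G$ is denoted by $D(z;G)$.

**Definition 2.2.** For $u\in\mathcal C$, the rate function $I(u)$ is the infimum of $\mathcal A(z)$ over the extended paths on $[0,T]$ with map $u$ and initial state $(u_0,0,0)$. As usual, $\inf\emptyset=\infty$.

The cost $D$ is invariant under time reversal. Taking $\phi=1$ in (2.4) and using $-\partial_tu\cdot\tau\le\frac14|\partial_tu-\tau|^2$ gives
$$
\mathcal A(z)=D(z)+\mathcal E(z_b)-\mathcal E(z_{a-}),\qquad \mathcal E(z_t)-\mathcal E(z_{a-})\le\min\{D(z),\tfrac12\mathcal A(z)\}.\tag{2.5}
$$

## 3. Estimates for the torque

In this section we prove the trace estimate for $m$, and we use it to join nearby maps by regular paths. For $h\in(0,1]$ and a distribution $m\in H^{-1}$ of mean zero, let
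$$[m]_h^2=\langle m,(h^{-1}-\Delta)^{-1}m\rangle .$$
Then $[m]_h^2\le h\|m\|^2$. As $h\to0$, we have $[m]_h\to0$ uniformly on compact subsets of $H^{-1}$.

**Lemma 3.1.** *Let $u\in\mathcal H(a,b)$ with $E(u)\le\Lambda$ and $h=b-a\in(0,1]$. Then, for $C=C(\Lambda)$,*
$$
[m(u(a))]_h^2+[m(u(b))]_h^2+\|m(u(b))-m(u(a))\|_{H^{-1}}^2\le C\int_a^b\big(\|\partial_tu\|^2+\|\tau(u)\|^2\big)\,dt .
$$

*Proof.* Let $a=0$, write $m_t=m(u(t))$, and denote the integral on the right by $L$. For $i\ge0$, let $S_i$ be the Fourier projection onto $2^i\le|k|<2^{i+1}$. Then $\|S_if\|\le C2^i\|f\|_{L^1}$, and $[m]_h^2$ is comparable to $\sum_i\min(h,4^{-i})\|S_im\|^2$. For $v,w\in X$,
$$
j(w)-j(v)=\nabla\big(v\times(w-v)\big)+(w-v)\times\nabla(w+v).
$$
The last term has $L^1$ norm at most $C\|w-v\|$. Therefore
$$
\|S_i(m_t-m_0)\|\le C4^i\int_0^t\|\partial_tu\|\,ds.\tag{3.1}
$$

Suppose first that $4^{-i}\le h$. Averaging over $t\in J_i=[4^{-i-1},4^{-i}]$ gives
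$$
4^{-i}\|S_im_0\|^2\le C\int_{J_i}\Big(\|m_t\|^2+\Big(\frac1t\int_0^t\|\partial_tu\|\,ds\Big)^2\Big)dt .
$$
The intervals $J_i$ do not overlap, so by Hardy's inequality the sum over these $i$ is at most $CL$. The same bound holds at time $h$.

For the indices with $4^{-i}>h$, we use $(\int_0^t\|\partial_tu\|)^2\le hL$ in (3.1) and sum the geometric series. This gives
$$
h\sum_{4^{-i}>h}\|S_im_0\|^2\le2\int_0^h\|m_t\|^2dt+CL,\qquad \sum_{4^{-i}>h}4^{-i}\|S_i(m_h-m_0)\|^2\le CL .
$$
The first of these also holds at time $h$, and the claim follows. ∎

Together with (2.4), the lemma shows that an extended path of duration at most one with $\mathcal E\le\Lambda$ satisfies
$$
d(z_{a-},z_b)\le C(\Lambda)\big(D(z)+D(z)^{1/2}\big).\tag{3.2}
$$

**Lemma 3.2.** *There is $\delta_0>0$ with the following property. Let $B$ be a disc, and let $v_k\rightharpoonup v$ in $H^1(B;S^2)$ with $\int_B|\nabla v_k|^2\le\delta_0$. Assume that $m(v_k)-m(v)=\nabla\cdot f_k$ with $f_k\to0$ in $L^2(B)$. Then $v_k\to v$ in $H^1_{\rm loc}(B)$.*

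*Proof.* The bracket $\{f,g\}=\partial_1f\times\partial_2g-\partial_2f\times\partial_1g$ is symmetric, and $\operatorname{curl}j(v)=\{v,v\}$. For $\chi\in C_c^\infty(B)$ put $w_k=\chi(v_k-v)$ and $Y_k=\chi(j(v_k)-j(v))$. In $H^{-1}(\mathbb R^2)$,
$$
Y_k\to0,\qquad\nabla\cdot Y_k\to0,\qquad\operatorname{curl}Y_k-\{w_k,v_k+v\}\to0 .
$$
The last statement uses that $|v_k-v||\nabla(v_k+v)|\to0$ in $L^{3/2}$.

Wente's inequality [Wen69] states that $\|\{f,g\}\|_{H^{-1}}\le C\|\nabla f\|_{L^2}\|\nabla g\|_{L^2}$ on $\mathbb R^2$. We apply it after extending $v_k+v$ by inversion in $\partial B$. Since $\nabla v=j(v)\times v$, we obtain
$$
\|\nabla w_k\|_{L^2}\le\|Y_k\|_{L^2}+o(1)\le C\delta_0^{1/2}\|\nabla w_k\|_{L^2}+o(1),
$$
with a universal constant $C$. It suffices to take $C\delta_0^{1/2}<1$. ∎

We use Struwe's local theory in the following form, after decreasing $\delta_0$ if necessary.

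**Theorem 3.3** ([Str85]). *For every $\Lambda$ there are $c\in(0,1)$ and $C$ such that the following holds. Let $v\in X$ and $r\le1/4$ satisfy $E(v)\le\Lambda$ and $\sup_x\int_{B_r(x)}|\nabla v|^2\le\delta_0$. Then $\partial_tw=\tau(w)$, $w(0)=v$, has a unique solution in $\mathcal W(0,cr^2)$. It is smooth for $t>0$, and for $t\ge0$ if $v$ is smooth. It satisfies*
$$
\|\nabla^2w(t)\|^2\le C\big(r^{-2}+\|\tau(w(t))\|^2\big).\tag{3.3}
$$

**Lemma 3.4.** *In the setting of Theorem 3.3, for $h\le cr^2$ and $C=C(\Lambda)$,*
$$
\int_0^h\|\tau(w)\|^2dt\le C[m(v)]_h^2.\tag{3.4}
$$
*If $\tau(v)\in L^2$, then $v\in H^2$ and $\|\nabla^2v\|^2\le C(r^{-2}+\|\tau(v)\|^2)$. In particular, $\mathcal H\cap C([a,b];H^1)=\mathcal W$.*

*Proof.* The torque $m=w\times\partial_tw$ satisfies $|m|=|\partial_tw|$ and
$$\partial_tm=\Delta m+2\nabla\cdot(\partial_tw\times\nabla w).$$
We test with $q=(h^{-1}-\Delta)^{-1}m$. Ladyzhenskaya's inequality gives $\|\nabla q\|_{L^4}^2\le C[m]_h\|m\|$, so
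$$
\frac12\frac d{dt}[m]_h^2+\|m\|^2\le h^{-1}[m]_h^2+C\|m\|^{3/2}[m]_h^{1/2}\|\nabla w\|_{L^4}\le\frac12\|m\|^2+\big(h^{-1}+C\|\nabla w\|_{L^4}^4\big)[m]_h^2 .
$$
By (3.3) and the energy identity, $\int_0^h\|\nabla w\|_{L^4}^4\le C$. Gronwall's inequality proves (3.4).

If $\tau(v)\in L^2$, then (3.3) and (3.4) give $h^{-1}\int_0^h\|\nabla^2w\|^2\le C(r^{-2}+\|\tau(v)\|^2)$, and we let $h\to0$. The last claim follows because $r$ can be chosen uniformly on a compact subset of $X$. ∎

**Lemma 3.5.** *For every compact $\mathcal K\subset X$ there are $\eta_0>0$ and $C$ such that the following holds. If $v,v'\in\mathcal K$ and*
$$
Q:=h+h^{-1}\|v-v'\|^2+[m(v)]_h^2+[m(v')]_h^2\le\eta_0,
$$
*then there is $u\in\mathcal W(0,h)$ from $v$ to $v'$ with $\int_0^h(\|\partial_tu\|^2+\|\nabla^2u\|^2)\le CQ$. It is piecewise smooth in time if $v$ and $v'$ are smooth.*

*Proof.* Let $w$ and $w'$ be the flows from $v$ and $v'$. By (3.3) and (3.4), both satisfy the required integral bound on $[0,h]$. Choose $s,s'\in(0,h/3)$ with $\|\nabla^2w(s)\|^2+\|\nabla^2w'(s')\|^2\le CQ/h$. We also have $\|w(s)-w'(s')\|^2\le ChQ$. Agmon's inequality $\|f\|_{L^\infty}^2\le C\|f\|\|f\|_{H^2}$ then gives $\|w(s)-w'(s')\|_{L^\infty}^2\le CQ\le1$.

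Let $p$ interpolate linearly from $w(s)$ to $w'(s')$ on $[s,h-s']$. Then $|p|\ge1/2$. Since $\|\nabla p\|_{L^4}^2\le C\|\nabla^2p\|$, the path $p/|p|$ satisfies the required bound. We follow $w$, then $p/|p|$, and then $w'$ backwards. ∎

## 4. Collapse and restoration of bubbles

In this section we introduce paths with finitely many explicit singularities. In Section 4.1 we approximate them by regular paths. In Section 4.2 we use them to join states that are close for $d$.

### 4.1. Elementary paths

We identify $\mathbb R^2$ with $\mathbb C$. A *chart* is a map $\Pi\circ O$, where $\Pi:S^2\to\mathbb C\cup\{\infty\}$ is the stereographic projection and $O\in O(3)$. Its *sign* is $\pm$ if meromorphic functions represent maps with $e_\mp=0$. The sign depends only on $\det O$. If $f$ represents $u$ in a fixed chart, then
$$
|\partial_tu|=\frac{2|\partial_tf|}{1+|f|^2},\qquad|\tau(u)|=\frac8{1+|f|^2}\Big|\partial\bar\partial f-\frac{2\bar f\,\partial f\,\bar\partial f}{1+|f|^2}\Big|.\tag{4.1}
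$$
Let $f=f_0+\lambda/y$ on a disc about $0$, with $f_0$ bounded and continuous. Then
$$
1+|f|^2\ge c\Big(1+\frac{|\lambda|^2}{|y|^2}\Big),\qquad\frac{4|\lambda|^2\,dy}{|y|^4(1+|f|^2)^2}\rightharpoonup4\pi\delta_{\{y=0\}}\quad\text{as }\lambda\to0.\tag{4.2}
$$
The limit follows from the substitution $y=\lambda y'$ and dominated convergence.

A point $(t_0,x_0)$ is a *collapse* of $u$ if, in some chart and in a neighbourhood of this point, $u$ is represented by
$$
f_0(x)+\frac{\lambda_0\,(t_0-t)_+}{x-x_0},\qquad f_0\text{ holomorphic},\quad\lambda_0\in\mathbb C\setminus\{0\}.\tag{4.3}
$$
An *expansion* is the time reversal of a collapse. Both carry the sign of the chart.

**Definition 4.1.** An *elementary path* on $[a,b]$ consists of a map $u$ and finitely many signed, continuous, piecewise smooth curves $\gamma_j$ in $\mathbb T^2$, defined on closed subintervals, with the following properties.

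1. Apart from finitely many collapses and expansions, at distinct times in $(a,b)$, the map $u$ is continuous and is smooth on each of finitely many closed time slabs.
2. At each collapse exactly one curve begins, and at each expansion exactly one curve ends. This curve has the sign of the singular point and is constant near it.
3. All other curves begin at time $a$ or end at time $b$, respectively.

We let $n_t^\pm$ be the sum of $\delta_{\gamma_j(t)}$ over the curves of sign $\pm$ that are defined at time $t$.

Near a singular point we have $\tau(u)=0$ and
$$|\partial_tu|\le\frac{C|x-x_0|}{|x-x_0|^2+|t-t_0|^2},$$
which is square integrable in space and time. By (4.2), the measures $\mu^\pm(z_t)$ are continuous at $t_0$. Hence an elementary path is an extended path with $\sigma=0$ and $\mathcal T=2\pi\sum_j\int|\dot\gamma_j|^2$. Elementary paths can be reversed and concatenated.

**Proposition 4.2.** *Let $z$ be an elementary path on $[a,b]$ with $N(z_a)=0$. Then there are $u_k\in\mathcal W(a,b)$ with $u_k(a)=u(a)$, such that $u_k\to u$ in $C([a,b];L^2)$ and $A(u_k)\to\mathcal A(z)$.*

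*Proof.* By induction, it suffices to remove one curve and its singular endpoints while changing $u$ and $\mathcal A$ arbitrarily little. Let $\gamma$ be a curve, defined on $[t_0,t_1]$. It begins at a collapse with coefficient $\lambda_0$. It ends at time $b$, or at an expansion with coefficient $\lambda_1$. After a small perturbation, $\gamma$ avoids all other singular points.

For $p\in S^2$, the charts of a given sign that send $p$ to $\infty$ form a circle in a connected three-manifold. We can therefore choose a smooth family of charts $\Pi\circ O(t)$ in which $u(t,\gamma(t))$ is finite, and which agrees near the singular endpoints with the charts of (4.3). For small $r$, the function
$$
f(t,y)=\Pi\big(O(t)u(t,\gamma(t)+y)\big)
$$
is finite and piecewise smooth on $[t_0,t_1]\times\bar B_{2r}$. This tube avoids the other singular points, and $f$ is holomorphic in $y$ for $t$ near a singular endpoint.

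**Removing the antiholomorphic derivative.** Let $\eta_\rho$ be a smooth logarithmic cutoff, equal to one on $B_{\rho^2}$ and supported in $B_\rho$, with $|y||\nabla\eta_\rho|+|y|^2|\nabla^2\eta_\rho|\le C/|\log\rho|$. Then $\|\bar y\eta_\rho\|_{H^2}^2\le C/|\log\rho|$. Replace $f$ by
$$f-\bar\partial f(t,0)\,\bar y\,\eta_\rho(y).$$
This does nothing near the singular endpoints. As $\rho\to0$, it changes $u$ by $o(1)$ uniformly, and it changes $\partial_tu$ and $\tau(u)$ by $o(1)$ in $L^2$. We may thus assume that $|\bar\partial f(t,y)|\le C|y|$.

**Inserting the bubble.** Let $\chi\in C_c^\infty(B_{2r})$ equal one on $B_r$. Let $\kappa:[t_0,t_1]\to\mathbb C\setminus\{0\}$ be smooth, with $\kappa(t_i)=\lambda_i$ at the singular endpoints. Define $u^\delta$ on the tube by
$$
f^\delta=f+\lambda\,\chi(y)/y,\qquad\lambda=\delta\kappa(t).
$$
On $[t_0-\delta,t_0]$ we add $\lambda_0(t-t_0+\delta)\chi(y)/y$ to (4.3), and we proceed symmetrically after an expansion. On these short intervals $u^\delta$ is harmonic and stationary in $B_r$, and it has bounded derivatives in $B_{2r}\setminus B_r$. Their contribution to the change of the action tends to zero. The singular endpoints of $\gamma$ have now disappeared.

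On the tube, with constants independent of $\delta$,
$$
|\partial\bar\partial f^\delta|\le C,\qquad|\bar\partial f^\delta|\le C|y|,\qquad\frac{|\partial f^\delta|}{1+|f^\delta|^2}\le C+\frac{C|\lambda|}{|\lambda|^2+|y|^2}\le\frac C{|y|}.
$$
By (4.1), $\tau(u^\delta)$ is bounded there.

In $\partial_tu^\delta$, the terms coming from $\dot O$, from the derivatives of $f$ and $\chi$, and from $\dot\lambda$ are bounded. For the last of these we use $|\dot\lambda|\le C|\lambda|$ and (4.2). The remaining term $\theta^\delta$ comes from the motion of the pole, and
$$
|\theta^\delta|=\frac{2|\dot\gamma|\,|\lambda|\,|\chi|}{|y|^2(1+|f^\delta|^2)}.
$$
By (4.2), $\theta^\delta\to0$ in $L^1$ and $\iint|\theta^\delta|^2\to4\pi\int|\dot\gamma|^2$. The function $\partial_tu^\delta-\tau(u^\delta)-\theta^\delta$ is bounded on the tube and converges almost everywhere to $\partial_tu-\tau(u)$. Therefore $A(u^\delta)\to A(u)+2\pi\int|\dot\gamma|^2$, while $u^\delta\to u$ in $C([a,b];L^2)$. ∎

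### 4.2. Negligible paths

A sequence of elementary paths is *negligible* if the energies are bounded and both the durations and the costs $D$ tend to zero. By (3.2), the distance between their endpoints then tends to zero.

**Lemma 4.3.** *Let $v_k\in X$ be smooth, with $v_k\rightharpoonup v$ in $H^1$ and $m(v_k)\to m(v)$ in $H^{-1}$. Along a subsequence, there are negligible paths from $(v_k,0,0)$ to smooth states whose maps converge to $v$ strongly in $H^1$.*

*Proof.* Suppose that, for some $r>0$, we have $\sup_x\int_{B_r(x)}|\nabla v_k|^2\le\delta_0$ along a subsequence. Then Lemma 3.2 gives strong convergence and there is nothing to do. Otherwise there are $r_k\to0$ and $x_k$ with
$$
\int_{B_{r_k}(x_k)}|\nabla v_k|^2=\sup_x\int_{B_{r_k}(x)}|\nabla v_k|^2=\delta_0 .
$$
In this case we construct negligible paths from $(v_k,0,0)$ to smooth states with $N=1$. By (3.2), the maps of these states again satisfy the hypotheses, and their energy is $E(v_k)-4\pi+o(1)$. We then repeat the construction, keeping the collapsed bubbles at rest. It stops after finitely many steps.

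**The smallest bubble.** Let $w_k$ be the flow from $v_k$ and $h_k=cr_k^2$. By (3.4), $\int_0^{h_k}\|\tau(w_k)\|^2\to0$. Choose $s_k\in(0,h_k)$ with $r_k\|\tau(w_k(s_k))\|\to0$. The flows on $[0,s_k]$ are negligible.

We pass to the variables $y=(x-x_k)/r_k$ and $t/r_k^2$, which preserve $D$. Let $U_k$ and $U_k'$ be the rescalings of $v_k$ and $w_k(s_k)$. On the whole rescaled torus,
$$
\|U_k-U_k'\|_{L^2}\to0,\qquad\|\tau(U_k')\|_{L^2}\to0,\qquad\|\nabla^2U_k'\|_{L^2}\le C .
$$
A subsequence of $U_k'$ converges in $W^{1,4}_{\rm loc}$, and hence by the equation in $H^2_{\rm loc}$, to a harmonic map $\omega:\mathbb R^2\to S^2$ of finite energy.

The functions $|\nabla\Delta^{-1}m(v_k)|^2$ are equi-integrable. Hence $m(U_k)=\nabla\cdot f_k$ with $f_k\to0$ in $L^2_{\rm loc}$. Lemma 3.2, applied on unit discs, shows that $U_k\to\omega$ in $H^1_{\rm loc}$. In particular $\omega$ is not constant.

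A finite-energy harmonic map on $\mathbb R^2$ extends smoothly to $S^2$ [SaU81], and a harmonic map from $S^2$ to $S^2$ is holomorphic or antiholomorphic [EW76]. Thus $\omega$ is represented by a rational function $f$. We choose the chart so that $\infty$ is a regular value different from $f(\infty)$. Then $f$ has a simple pole $y_0$, with residue $\lambda_0$, and $|f'(y)|\le C|y|^{-2}$ at infinity.

**The collapse.** Let $\chi\in C_c^\infty(B_2;[0,1])$ equal one on $B_1$, and let $L$ be large. We perform three operations.

First, for $t\in[0,1]$, we follow the projection to $S^2$ of $U_k'+t\chi(y/2L)(\omega-U_k')$. As $k\to\infty$, its cost tends to zero, and the tension of its endpoint tends to zero in $L^2$. The endpoint equals $\omega$ on $B_{2L}$.

Second, we keep the map fixed outside $B_{2L}$, and in $B_{2L}$ we follow
$$
f(y)-\frac t{L^2}\,\frac{\lambda_0\,\chi(y/L)}{y-y_0},\qquad t\in[0,L^2].
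$$
This function is meromorphic in $B_L$. By (4.1), the tension is $O(L^{-3})$ on $B_{2L}\setminus B_L$, so $\int_{B_{2L}}|\tau|^2\le CL^{-4}$. By (4.1) and (4.2),
$$\int|\partial_tu|^2\,dy\le CL^{-4}\big(\log L+|\log(1-t/L^2)|\big).$$

Third, we keep the map fixed for one unit of time. This creates a collapse at $y_0$, to which we attach a constant curve.

The total cost satisfies $\limsup_kD\le CL^{-2}\log L$. We let $L=L_k\to\infty$ slowly enough that the costs and $L_kr_k$ tend to zero. In the original variables, the resulting paths are negligible. ∎

**Corollary 4.4.** *Let $z_k=(v_k,n_k^+,n_k^-)$ be states of bounded energy, with $v_k\to v$ in $L^2$ and $m(v_k)\to m(v)$ in $H^{-1}$. Then a subsequence converges for $d$ to a state with map $v$.*

*Proof.* By density we may assume that the $v_k$ are smooth. By Lemma 4.3 and (3.2), we may then assume that $v_k\to v$ in $H^1$. Finally, sums of a bounded number of unit Dirac masses form a compact set. ∎

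**Corollary 4.5.** *If two sequences of smooth states converge for $d$ to the same state, then along a subsequence they are joined by negligible paths.*

*Proof.* Let $(v,n^+,n^-)$ be the limit. We apply Lemma 4.3 to both sequences, with the existing bubbles at rest. We may therefore assume that both sequences of maps converge to $v$ in $H^1$. The bubbles of both sequences then converge to $n^\pm$, so they can be matched with distances tending to zero. We join the maps by Lemma 3.5 and the matched bubbles by geodesics, in a time $h_k$ that tends to zero sufficiently slowly. ∎

## 5. Density of elementary paths

In this section we approximate arbitrary extended paths. We treat a single nucleation in Lemma 5.2, and paths without jumps in Proposition 5.3.

**Definition 5.1.** An extended path $z$ on $[a,b]$ is *approximable* if there are elementary paths $z^k$ on $[a,b_k]$, with $b_k\to b$, such that
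$$
d(z^k_a,z_{a-})+d(z^k_{b_k},z_b)+\sup_{t\ge a}\|u^k(t\wedge b_k)-u(t\wedge b)\|\to0,\qquad\limsup_kD(z^k)\le D(z).
$$

By Corollary 4.5, a finite concatenation of approximable paths is approximable. Suppose that $u\in\mathcal W$ and that the bubbles move along finitely many $H^1$ curves, with $\sigma=0$. Then the path is approximable by mollification.

**Lemma 5.2.** *Let $z=(v,n^+,n^-)$ and $z'=(v,n^++\delta_{x_0},n^-+\delta_{x_0})$. The instantaneous jumps from $z'$ to $z$ and from $z$ to $z'$, which have cost $D=8\pi$, are approximable.*

*Proof.* By time reversal it suffices to treat the jump from $z'$ to $z$. We keep the other bubbles at rest, so we may assume that $n^\pm=0$. By density we may assume that $v$ is smooth and constant near $x_0$.

**A pair below the threshold.** Take a chart in which $v(x_0)$ is $0$. Consider the Lipschitz map represented by $y/\lambda$ for $|y|\le1$ and by $1/(\lambda\bar y)$ for $|y|\ge1$. It has $\int e_\pm=4\pi/(1+\lambda^2)$. Its current differs by $O(\lambda)$ in $L^2(\mathbb R^2)$ from the sum of the currents of the two harmonic maps $y/\lambda$ and $1/(\lambda\bar y)$, and this sum is divergence free.

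Fix $\theta>0$. Taking $\lambda$ small, cutting off at infinity, and mollifying, we obtain a smooth map $P:\mathbb R^2\to S^2$ with three properties:

- $P=v(x_0)$ outside a compact set;
- $4\pi-\theta<\int e_\pm(P)<4\pi$;
- $j(P)$ is within $\theta$ in $L^2$ of a divergence-free field.

Let $v_r$ be obtained from $v$ by inserting $P((\cdot-x_0)/r)$. Then
$$
\limsup_{r\to0}d\big((v_r,0,0),z'\big)\le C\theta,\qquad E(v_r)\le E(v)+8\pi .
$$

**The pair dissolves.** Let $w_r$ be the smooth flow from $v_r$. By (2.2),
$$\frac d{dt}\int\phi^2e_\pm(w_r)\le2\int|\nabla\phi|^2e_\pm(w_r).$$
Hence there are $\rho,\kappa,t_0>0$, independent of small $r$, such that
$$
\sup_x\int_{B_\rho(x)}e_\pm(w_r(t))\le4\pi-\kappa\tag{5.1}
$$
for $t\le t_0$, as long as the flow exists.

A path in $\mathcal H$ that satisfies (5.1) is continuous in $H^1$. Indeed, by Lemma 3.1 and Corollary 4.4, a loss of compactness would produce an atom of mass at least $4\pi$ in the limit of $e_+$ or $e_-$. By Theorem 3.3, $w_r$ therefore exists and is smooth on $[0,t_0]$. Along a sequence $r\to0$, it converges in $C([0,t_0];L^2)$ to some $w\in\mathcal H$ with $w(0)=v$. The limit satisfies (5.1) by lower semicontinuity, so it is continuous in $H^1$.

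For $h<t_0$ choose $s_r\in(0,h)$ with $\|\tau(w_r(s_r))\|^2\le C/h$, and pass to a subsequence with $s_r\to s$. By Corollary 4.4 and (5.1), $w_r(s_r)\to w(s)$ in $H^1$. The cost $D$ of the flow on $[0,s_r]$ equals its loss of energy, which is at most
$$8\pi+E(v)-E(w(s))+o(1).$$
As $h\to0$, we have $w(s)\to v$ in $H^1$. We conclude by sending $r$, then $h$, and then $\theta$ to zero. ∎

**Proposition 5.3.** *Let $z$ be an extended path on $[a,b]$ such that $|\sigma|(\{t\}\times\mathbb T^2)=0$ for every $t$. Then $\sigma=0$, and $z$ is approximable.*

*Proof.* We argue by induction on $M=\max_tN(z_t)$. By (3.2), $t\mapsto z_t$ is continuous for $d$. By (2.3), the set
$$\Sigma=\{t:N(z_t)=M\}$$
is compact, and $u:\Sigma\to H^1$ is continuous. Hence $\mathcal K=u(\Sigma)$ is compact in $X$.

The induction hypothesis applies on the compact subintervals of each component of $[a,b]\setminus\Sigma$. If $M=0$ there are no such components. By continuity and a diagonal argument, on the closure of each component $\sigma$ vanishes and $z$ is approximable.

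Fix a small $\eta>0$. Constants below may depend on $z$ but not on $\eta$. Remove finitely many components, including those that contain $a$ or $b$, so that the union $G$ of the remaining ones satisfies
$$
|G|+D(z;G)\le\eta .
$$
What is left of $[a,b]$ is a finite union of closed intervals $J$ with endpoints in $\Sigma$. We call the components of $G$ *gaps*, and we modify $z$ on them.

**The map.** On a gap $(s,t)$ of length $h$, Lemma 3.1 gives
$$
h+h^{-1}\|u(t)-u(s)\|^2+[m(u(s))]_h^2+[m(u(t))]_h^2\le C\big(h+D(z;(s,t))\big).
$$
Let $\tilde u$ be the path of Lemma 3.5 on each gap, and let $\tilde u=u$ elsewhere. Summing over the gaps,
$$
\int_G\big(\|\partial_t\tilde u\|^2+\|\nabla^2\tilde u\|^2\big)dt\le C\eta.\tag{5.2}
$$
The difference $\tilde u-u$ is a square-summable series of functions in $H^1_0(s,t;L^2)$ with disjoint supports. Hence $\tilde u\in H^1(J;L^2)$, and $\partial_t\tilde u=\partial_tu$ almost everywhere on $\Sigma$. By Lemma 3.4, $\|\nabla^2u\|^2\le C(1+\|\tau(u)\|^2)$ almost everywhere on $\Sigma$. Therefore $\tilde u\in\mathcal W(J)$.

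**The trajectories.** Fix a sign and omit it from the notation. Let $\nu_t=\mu(z_t)-e(\tilde u(t))\,dx$, so that $\nu_t=4\pi n_t$ on $\Sigma$. Subtracting (2.2) for $\tilde u$ from (2.4), we find for $s<t$ in $J$ that
$$
\int\phi\,d(\nu_t-\nu_s)=\int_s^t\!\!\int\nabla\phi\cdot d\Gamma_r\,dr+\int_{[s,t]\times\mathbb T^2}\phi\,d\varsigma,\tag{5.3}
$$
where
$$
\Gamma=\big(F(u)-F(\tilde u)\big)dx+4\pi Vn,\qquad\varsigma=4\pi\sigma-\tfrac12\big(\partial_tu\cdot\tau(u)-\partial_t\tilde u\cdot\tau(\tilde u)\big)dx\,dt .
$$
The function $\ell(r)=|\Gamma_r|(\mathbb T^2)$ is square integrable, and $\varsigma$ charges no time slice. By (5.2),
$$\int_G\ell^2+|\varsigma|(G\times\mathbb T^2)\le C\eta .$$

Let $s<t$ be points of $\Sigma\cap J$ with $|\varsigma|([s,t]\times\mathbb T^2)\le2\pi$. Taking $\phi=1$ shows that $n_s$ and $n_t$ have the same number of atoms. Let $d_1=d_1(n_s,n_t)$ be the least sum of distances over all matchings of these atoms.

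This minimum does not change if the distance is truncated at the level $d_1$. Kantorovich duality for the truncated distance gives a $1$-Lipschitz function $\phi$ with $0\le\phi\le d_1$ and $\int\phi\,d(n_t-n_s)=d_1$. After mollifying $\phi$, (5.3) gives $4\pi d_1\le\int_s^t\ell+2\pi d_1$. Hence
$$
d_1(n_s,n_t)\le\int_s^t\ell\,dr.\tag{5.4}
$$

For small $\eta$, this applies to the endpoints of every gap and to all sufficiently close points of $\Sigma\cap J$. Define $\tilde n=n$ on $\Sigma\cap J$, and on each gap move optimally matched atoms along geodesics at constant speed. Then $\tilde n$ satisfies (5.4) for all $s<t$ in $J$, with $\ell$ replaced by the function $\tilde\ell$ obtained by averaging $\ell$ over each gap. It follows that
$$\tilde n_t=\sum_j\delta_{\gamma_j(t)},\qquad\gamma_j\in H^1(J),\qquad|\dot\gamma_j|\le\tilde\ell .$$
Indeed, one matches optimally along dyadic partitions and applies the Arzelà–Ascoli theorem, as in the selection theorem for multiple-valued functions [DS11]. In particular, $\sum_j\int_G|\dot\gamma_j|^2\le C\eta$.

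**The velocities.** For almost every $t\in\Sigma\cap J$ we have $\Gamma_t=4\pi Vn_t$. We differentiate (5.3) at such times along $\Sigma$, for $\phi$ in a countable dense subset of $C^1$. For almost every $t\in\Sigma\cap J$ and then for all $\phi\in C^1$,
$$
4\pi\Big|\sum_j\nabla\phi(\gamma_j(t))\cdot\big(\dot\gamma_j(t)-V(t,\gamma_j(t))\big)\Big|\le k(t)\|\phi\|_{L^\infty}.
$$
Here $k(t)<\infty$ is the derivative of the time marginal of $|\varsigma|$.

The gradient of $\phi$ can be prescribed at finitely many points while $\|\phi\|_{L^\infty}$ is arbitrarily small. Moreover $\dot\gamma_i=\dot\gamma_j$ almost everywhere on $\{\gamma_i=\gamma_j\}$. Therefore $\dot\gamma_j=V(\cdot,\gamma_j)$ almost everywhere on $\Sigma\cap J$.

**The conclusion.** On each $J$, the map $\tilde u$ and the curves of both signs form an approximable extended path $\tilde z$ with zero source. It agrees with $z$ on $\Sigma\cap J$, together with its velocities almost everywhere, and $D(\tilde z;G)\le C\eta$. Set $\tilde z=z$ on the removed components.

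Then $\tilde z$ is a finite concatenation of approximable paths. It has the same endpoints as $z$, and
$$D(\tilde z)\le D(z)+C\eta,\qquad\sup_t\|\tilde u-u\|\le C\eta .$$
Letting $\eta\to0$ proves that $z$ is approximable.

Finally, we subtract (2.4) for $\tilde z$ from (2.4) for $z$, at $t=b$. All terms except the source cancel outside $G$, so $|\int\phi(x)\,d\sigma|\le C\eta\|\phi\|_{C^1}$. Hence this integral vanishes. The same argument applies on every subinterval of $[a,b]$, which gives $\sigma=0$. ∎

**Theorem 5.4.** *Every extended path is approximable, and its source $\sigma$ is a finite integer combination of Dirac masses.*

*Proof.* By Lemma 3.1, $m(u(t))$ is continuous in $H^{-1}$. By (2.4), the measures $\mu^\pm(z_t)$ are right-continuous and have left limits. Corollary 4.4 then shows that $z_t$ is right-continuous for $d$ and has left limits $z_{t-}$, which are states with map $u(t)$.

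By (2.4), the restriction $\sigma_t$ of $\sigma$ to time $t$ equals $n_t^\pm-n_{t-}^\pm$ for both signs. It is therefore integer valued, and it is nonzero for only finitely many $t$. Its negative part is bounded by $n^+_{t-}$ and by $n^-_{t-}$. Hence each jump is a finite succession of the jumps of Lemma 5.2, with the annihilations performed first. Between the jumps, Proposition 5.3 applies. ∎

## 6. The lower semicontinuous envelope of the action

In this section we prove the lower bound that complements Theorem 5.4, and we identify the envelope. We call an extended path on $[0,T]$ *resting* if it starts from $(u_0,0,0)$ and has $V^\pm=0$ and $\sigma=0$. Regular paths from $u_0$ are resting. Lemma 7.2 will show that the solutions of (1.1) give resting paths after a small rotation.

**Proposition 6.1.** *Let $z^k$ be resting paths whose maps satisfy $\sup_kA(u_k)<\infty$. Then there is an extended path $z$ from $(u_0,0,0)$, with map $u$, such that $\mathcal A(z)\le\liminf_kA(u_k)$ and, along a subsequence,*
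$$u_k\to u\ \text{ in }\mathcal C,\qquad\partial_tu_k-\tau(u_k)\rightharpoonup\partial_tu-\tau(u)\ \text{ in }L^2 .$$

*Proof.* We first pass to a subsequence that attains the lower limit. By (2.5), $\mathcal E(z^k_t)$ and $D(z^k)$ are bounded. Along a further subsequence, $u_k\to u\in\mathcal H$ in $\mathcal C$, and
$$
a_k=\partial_tu_k-\partial_tu,\qquad b_k=\tau(u_k)-\tau(u),\qquad q_k^\pm=p_\pm(u_k)-p_\pm(u)
$$
converge weakly to zero in $L^2$. We may also assume that, as measures on $[0,T]\times\mathbb T^2$,
$$
|a_k|^2\rightharpoonup\alpha,\qquad|b_k|^2\rightharpoonup\beta,\qquad-a_k\cdot b_k\rightharpoonup8\pi\bar\sigma,\qquad F_\pm(u_k)-F_\pm(u)\rightharpoonup\Gamma^\pm .
$$
Then $16\pi|\bar\sigma|\le\alpha+\beta$. The fluxes are bounded in $L^2(0,T;L^1)$, so $\Gamma^\pm$ charge no time slice. Let $\sigma$ be the restriction of $\bar\sigma$ to $\{t<T\}$.

**The states.** Define $\mu_t^\pm$ by (2.4), with initial value $e_\pm(u_0)\,dx$ and with $\Gamma^\pm$ in place of $4\pi V^\pm n^\pm dt$. Then $\mu^\pm(z_t^k)\rightharpoonup\mu_t^\pm$ for all but countably many $t$.

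By Fatou's lemma, for almost every $t$ the norms $\|\tau(u_k(t))\|$ are bounded along a subsequence. Corollary 4.4 then shows that $\mu_t^\pm=\mu^\pm(z_t)$ for a state $z_t=(u(t),n_t^+,n_t^-)$. The measures $\mu_t^\pm$ are right-continuous, and they are left-continuous at $T$. By Lemma 3.1 and Corollary 4.4, the same conclusion holds for every $t$.

**Separation of the two orientations.** For continuous $\psi\ge0$,
$$
\limsup_k\iint\psi|q_k^\pm|^2\,dx\,dt\le4\pi\iint\psi\,dn_t^\pm\,dt.\tag{6.1}
$$
The measure on the right is singular with respect to Lebesgue measure, so $q_k^\pm\to0$ in $L^1$.

By Lemma 3.4, $u_k(t)\in H^2$ for almost every $t$. The stress tensor $\Theta_{ij}=\partial_iu_k\cdot\partial_ju_k-\frac12|\nabla u_k|^2\delta_{ij}$ is symmetric and trace free, and $\nabla\cdot\Theta=\tau(u_k)\cdot\nabla u_k$. This is a Cauchy–Riemann system, whose fundamental solution belongs to $L^{3/2}(\mathbb T^2)$. Hence
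$$\|\Theta\|_{L^{3/2}}\le C(1+\|\tau(u_k)\|).$$
Since $|\Theta|$ is a constant multiple of $|p_+(u_k)||p_-(u_k)|$, the products $|q_k^+||q_k^-|$ are equi-integrable. They tend to zero in measure, and therefore
$$
|q_k^+||q_k^-|\to0\quad\text{in }L^1.\tag{6.2}
$$

**The velocities.** Up to terms that tend weakly to zero,
$$F_\pm(u_k)-F_\pm(u)=-\big(a_k\cdot q_k^\pm,\ \pm\,a_k\cdot(u_k\times q_k^\pm)\big).$$
The vectors $q_k^\pm$ and $u_k\times q_k^\pm$ are orthogonal, so the right-hand side has length at most $|a_k||q_k^\pm|$. Let $U\subset(0,T)$ be open, and let $\xi^\pm$ be continuous vector fields with compact support in $U\times\mathbb T^2$. By the Cauchy–Schwarz inequality, (6.1), and (6.2),
$$
\sum_\pm\int\xi^\pm\cdot d\Gamma^\pm\le\alpha(U\times\mathbb T^2)^{1/2}\Big(4\pi\sum_\pm\iint|\xi^\pm|^2\,dn_t^\pm\,dt\Big)^{1/2}.
$$
The Riesz representation theorem gives $\Gamma^\pm=4\pi V^\pm n_t^\pm\,dt$. Thus $z$ is an extended path, and $\mathcal T(z)\le\frac12\alpha(U\times\mathbb T^2)$ whenever $U$ has full measure.

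**The cost.** We have
$$\lim_kA(u_k)=A(u)+\lambda([0,T]\times\mathbb T^2),\qquad\lambda=\tfrac12(\alpha+\beta)+8\pi\bar\sigma\ge16\pi\bar\sigma_+ .$$
By Theorem 5.4, $\sigma$ is carried by finitely many time slices. Let $U$ be their complement in $(0,T)$. On $U\times\mathbb T^2$ we have $\lambda\ge\alpha/2$, which accounts for $\mathcal T(z)$. The remaining slices account for $16\pi\sigma_+$. ∎

**Theorem 6.2.** *For every $u\in\mathcal C$,*
$$
I(u)=\inf\Big\{\liminf_kA(u_k):\ u_k\in\mathcal W(0,T),\ u_k(0)=u_0,\ u_k\to u\text{ in }\mathcal C\Big\}.
$$
*The sublevel sets of $I$ are compact in $\mathcal C$.*

*Proof.* Proposition 6.1 shows that $I(u)$ is at most the right-hand side.

Conversely, let $z$ be an extended path from $(u_0,0,0)$ with map $u$, and let $z^k$ be the elementary paths given by Theorem 5.4. By (2.3), their initial states have $N=0$ for large $k$, and $u^k(0)\to u_0$ in $H^1$. By (2.5), $\limsup_k\mathcal A(z^k)\le\mathcal A(z)$.

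We replace $z^k$ by a regular path using Proposition 4.2. We precede it by a path from $u_0$ to $u^k(0)$ given by Lemma 3.5, with duration and action tending to zero. Finally, we rescale time linearly so that the total duration is $T$. The scaling factors tend to one and $D$ is bounded, so this changes the action by $o(1)$. This proves the formula.

In particular, $I$ is lower semicontinuous. By (2.5), its sublevel sets are bounded in $L^\infty(0,T;H^1)\cap H^1(0,T;L^2)$. They are therefore compact in $\mathcal C$. ∎

**Example 6.3.** Let $0<t_1<t_2<T$, and let $\chi$ be a smooth cutoff that equals one near $0$ and has small support. In a chart of positive sign, let $u$ be represented by
$$
(t_1-t)_+\frac{\chi(x-x_1)}{x-x_1}+(t-t_2)_+\frac{\chi(x-x_2)}{x-x_2},
$$
and let $u_0=u(0)$. The action $A(u)$ is finite.

If an extended path with this map has no nucleation, then (2.4) forces $n^-=0$, and $n^+$ consists of one atom that travels from $x_1$ at time $t_1$ to $x_2$ at time $t_2$. Any other extended path pays at least $16\pi$. This value is attained by leaving the first bubble at rest and nucleating a pair at $(t_2,x_2)$. This proves (1.6). In particular, $I(u)>A(u)$ if $x_1\ne x_2$.

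## 7. The large deviations principle

In Section 7.1 we reduce (1.1) to the deterministic setting. In Section 7.2 we prove the two large deviations bounds.

### 7.1. The solutions of (1.1)

Let $P_K$ be the Fourier projection onto $|k|\le K$, where $K\ge1$. Then $W^K$ is a standard Brownian motion in the finite-dimensional space $H_K=P_KL^2(\mathbb T^2;\mathbb R^3)$. The solution of (1.1) is the process given by the following theorem.

**Theorem 7.1** ([Hoc18]). *For $u_0\in X$ there are an adapted $X$-valued process $u^\varepsilon$, with paths in $\mathcal C\cap L^\infty(0,T;H^1)$, and an almost surely finite sequence of stopping times $0=\vartheta_0<\dots<\vartheta_L=T$, such that $u^\varepsilon(0)=u_0$ and the following holds. On each interval $[\vartheta_i,\vartheta_{i+1})$, the process is continuous in $H^1$, belongs to $L^2_{\rm loc}([\vartheta_i,\vartheta_{i+1});H^2)$, and solves (1.1) in $L^2$.*

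**Lemma 7.2.** *Let $\varepsilon K^6\le1$ and $\mathbb Q\ll\mathbb P$. Let $g$ be a progressively measurable $H_K$-valued process with $\int_0^T\|g\|^2<\infty$, such that $B=W^K-\varepsilon^{-1/2}\int_0^\cdot g$ is a Brownian motion under $\mathbb Q$. Then there is a random field $R(t,x)\in SO(3)$ such that*
$$\delta_\varepsilon:=\sup_t\|R-\mathrm{Id}\|_{W^{2,4}}\quad\text{satisfies}\quad\mathbb E_{\mathbb Q}\,\delta_\varepsilon^4\le C(\varepsilon K^6)^2,$$
*and $w=R^{\mathsf T}u^\varepsilon$ is $\mathbb Q$-almost surely the map of a resting path. On $\{\delta_\varepsilon\le1\}$, with norms in $L^2([0,T]\times\mathbb T^2)$,*
$$
\|\partial_tw-\tau(w)-w\times R^{\mathsf T}g\|_{L^2}\le C\delta_\varepsilon(1+\|g\|_{L^2}).\tag{7.1}
$$
*The constant depends only on $T$ and $E(u_0)$.*

*Proof.* For each $x$, let $R(\cdot,x)$ solve
$$d(Ry)=\sqrt\varepsilon\,(Ry)\times\circ\,dB(\cdot,x)\quad\text{for }y\in\mathbb R^3,\qquad R(0,x)=\mathrm{Id}.$$
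The solution takes values in $SO(3)$ and is smooth in $x$. The triple $(R,K^{-1}\nabla R,K^{-2}\nabla^2R)$ solves a linear Stratonovich system driven by $\sqrt\varepsilon K^{-l}\nabla^lB(\cdot,x)$, $l\le2$. These Brownian motions have variance at most $C\varepsilon K^2$ per unit time. The Burkholder–Davis–Gundy and Gronwall inequalities give
$$
\mathbb E_{\mathbb Q}\sup_t\big(|R-\mathrm{Id}|+K^{-1}|\nabla R|+K^{-2}|\nabla^2R|\big)^4\le C(\varepsilon K^2)^2 .
$$
Integration in $x$ proves the bound for $\delta_\varepsilon$.

On each interval $[\vartheta_i,\vartheta_{i+1})$, the product rule gives $\partial_tw=R^{\mathsf T}\tau(Rw)+w\times R^{\mathsf T}g$. The vector $R^{\mathsf T}\tau(Rw)$ is the component orthogonal to $w$ of
$$\Delta w+2R^{\mathsf T}\nabla R\cdot\nabla w+R^{\mathsf T}(\Delta R)w .$$
Since $W^{2,4}\subset W^{1,\infty}$, for almost every time,
$$
\|\partial_tw-\tau(w)-w\times R^{\mathsf T}g\|\le C\delta_\varepsilon(1+E(w))^{1/2}.
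$$
The path $w$ is regular on compact subintervals of $[\vartheta_i,\vartheta_{i+1})$, and there $\frac d{dt}E(w)\le\frac14\|\partial_tw-\tau(w)\|^2$. By lower semicontinuity, the energy cannot jump upwards at the times $\vartheta_i$. Gronwall's inequality now bounds $\sup_tE(w)$, and the bound is $C(1+\|g\|_{L^2}^2)$ if $\delta_\varepsilon\le1$. This proves (7.1). By (2.5) on each interval, it also proves that $w\in\mathcal H(0,T)$.

By (2.2), the measures $e_\pm(w(t))\,dx$ converge as $t\uparrow\vartheta_i$. By Lemma 3.1 and Corollary 4.4, their limits are $e_\pm(w(\vartheta_i))\,dx+4\pi\nu_i^\pm$, where $\nu_i^\pm$ are finite sums of unit Dirac masses. The choice $n_t^\pm=\sum_{0<\vartheta_i\le t}\nu_i^\pm$ defines a resting path. ∎

### 7.2. The upper and lower bounds

The lower bound uses the following weak–strong uniqueness property.

**Lemma 7.3.** *Let $z$ be an extended path from $(u_0,0,0)$ with $\sigma_+=0$, whose map $u$ solves (1.3). Let $\bar u\in\mathcal W(0,T)$ solve (1.3) with the same control and the same initial datum. Then $u=\bar u$.*

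*Proof.* Let $t_*\in[0,T]$ be the largest time such that $N(z_t)=0$ on $[0,t_*)$. On this interval $z$ has no jumps. By (2.3) and Lemma 3.4, $u\in\mathcal W(0,t)$ for every $t<t_*$. The control drops out of the equation for $|u-\bar u|^2$, and
$$
\frac12\frac d{dt}\|u-\bar u\|^2+\|\nabla(u-\bar u)\|^2=\frac12\int\big(|\nabla u|^2+|\nabla\bar u|^2\big)|u-\bar u|^2 .
$$
Both gradients belong to $L^4([0,t]\times\mathbb T^2)$. The inequalities of Ladyzhenskaya and Gronwall give $u=\bar u$ on $[0,t_*]$.

Since $\bar u$ is continuous in $H^1$, it follows that $z_{t_*-}=(\bar u(t_*),0,0)$. There is no nucleation, so $N(z_{t_*})=0$. If $t_*<T$, then right-continuity and (2.3) give $N=0$ on a larger interval, which is a contradiction. ∎

**Theorem 7.4.** *Let $u_0\in X$ and $T\in(0,\infty)$, and assume that $K(\varepsilon)\to\infty$ and $\varepsilon K(\varepsilon)^6\to0$. Then $I$ is a good rate function on $\mathcal C$. For every closed set $\mathcal F\subset\mathcal C$ and every open set $\mathcal O\subset\mathcal C$,*
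$$
\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(u^\varepsilon\in\mathcal F)\le-\inf_{\mathcal F}I,\qquad\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P(u^\varepsilon\in\mathcal O)\ge-\inf_{\mathcal O}I .
$$

*Proof.* The rate function is good by Theorem 6.2.

**The upper bound.** Suppose that $-\varepsilon\log\mathbb P(u^\varepsilon\in\mathcal F)\to\gamma<\infty$ along a sequence. Let $\mathbb Q_\varepsilon$ be $\mathbb P$ conditioned on $\{u^\varepsilon\in\mathcal F\}$. Its relative entropy $H_\varepsilon$ with respect to $\mathbb P$ satisfies $\varepsilon H_\varepsilon\to\gamma$.

We use Föllmer's representation of the drift [Föl85]. For bounded predictable $h$, the entropy inequality applied to the exponential martingale gives
$$\mathbb E_{\mathbb Q_\varepsilon}\int_0^T\langle h,dW^K\rangle\le H_\varepsilon+\frac12\,\mathbb E_{\mathbb Q_\varepsilon}\int_0^T\|h\|^2 .$$
By the Riesz representation theorem and Lévy's characterization, there is a process $g_\varepsilon$ as in Lemma 7.2 with $\frac12\mathbb E_{\mathbb Q_\varepsilon}\|g_\varepsilon\|_{L^2}^2\le\varepsilon H_\varepsilon$.

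Let $\gamma'>\gamma$. By Markov's inequality, $\mathbb Q_\varepsilon(\frac12\|g_\varepsilon\|_{L^2}^2\le\gamma')$ is bounded away from zero. Also $\delta_\varepsilon\to0$ in $\mathbb Q_\varepsilon$-probability. We can therefore choose one sample point for each small $\varepsilon$ such that the conclusions of Lemma 7.2 hold and
$$u^\varepsilon\in\mathcal F,\qquad\tfrac12\|g_\varepsilon\|_{L^2}^2\le\gamma',\qquad\delta_\varepsilon\to0 .$$
The corresponding resting paths $w^\varepsilon$ satisfy $w^\varepsilon-u^\varepsilon\to0$ in $\mathcal C$, and $\limsup A(w^\varepsilon)\le\gamma'$ by (7.1). Proposition 6.1 gives a limit point $u\in\mathcal F$ with $I(u)\le\gamma'$. Hence $\inf_{\mathcal F}I\le\gamma$.

**The lower bound.** By Theorem 6.2, it suffices to prove that
$$\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P(u^\varepsilon\in\mathcal O)\ge-A(\bar u)$$
for every $\bar u\in\mathcal O\cap\mathcal W(0,T)$ with $\bar u(0)=u_0$. This path solves (1.3) with $g=(\partial_t\bar u-\tau(\bar u))\times\bar u$, and $\frac12\|g\|_{L^2}^2=A(\bar u)$. Let $\mathbb Q_\varepsilon$ be the Girsanov measure for the deterministic control $P_Kg$. Its relative entropy satisfies $\varepsilon H_\varepsilon\le A(\bar u)$.

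We claim that $\mathbb Q_\varepsilon(u^\varepsilon\in\mathcal O)\to1$. If not, along a sequence we can choose sample points such that the conclusions of Lemma 7.2 hold, $u^\varepsilon\notin\mathcal O$, and $\delta_\varepsilon\to0$. By Proposition 6.1, a subsequence of $w^\varepsilon$ converges to the map $u\notin\mathcal O$ of an extended path $z$. By (7.1) and $P_Kg\to g$,
$$\partial_tw^\varepsilon-\tau(w^\varepsilon)\to u\times g\quad\text{strongly in }L^2 .$$
Thus $u$ solves (1.3), and $\mathcal A(z)\le\frac12\|u\times g\|_{L^2}^2=A(u)$. This forces $\sigma_+=0$. Lemma 7.3 gives $u=\bar u\in\mathcal O$, which is a contradiction.

The claim and the entropy inequality
$$
\mathbb Q_\varepsilon(u^\varepsilon\in\mathcal O)\,\log\frac1{\mathbb P(u^\varepsilon\in\mathcal O)}\le H_\varepsilon+\log2
$$
prove the lower bound. ∎

## References

- [BBC90] F. Bethuel, H. Brezis, J.-M. Coron, Relaxed energies for harmonic maps, in *Variational Methods*, Birkhäuser, 1990.
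- [BDH02] M. Bertsch, R. Dal Passo, R. van der Hout, Nonuniqueness for the heat flow of harmonic maps on the disk, *Arch. Ration. Mech. Anal.* 161 (2002).
- [BGJ17] Z. Brzeźniak, B. Goldys, T. Jegaraj, Large deviations and transitions between equilibria for stochastic Landau–Lifshitz–Gilbert equation, *Arch. Ration. Mech. Anal.* 226 (2017).
- [BGL26] Z. Brzeźniak, F. Gu, L. Li, Exit times and profiles for the one-dimensional stochastic Landau–Lifshitz–Gilbert equation, arXiv:2610.34823.
- [CDY92] K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, *J. Differential Geom.* 36 (1992).
- [DS11] C. De Lellis, E. Spadaro, $Q$-valued functions revisited, *Mem. Amer. Math. Soc.* 211 (2011).
- [DT95] W. Ding, G. Tian, Energy identity for a class of approximate harmonic maps from surfaces, *Comm. Anal. Geom.* 3 (1995).
- [EW76] J. Eells, J. C. Wood, Restrictions on harmonic maps of surfaces, *Topology* 15 (1976).
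- [FG23] B. Fehrman, B. Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift, *Invent. Math.* 234 (2023).
- [Föl85] H. Föllmer, An entropy approach to the time reversal of diffusion processes, in *Stochastic Differential Systems*, Springer, 1985.
- [Fre95] A. Freire, Uniqueness for the harmonic map flow in two dimensions, *Calc. Var. Partial Differential Equations* 3 (1995).
- [GH21] E. Gussetti, A. Hocquet, A pathwise stochastic Landau–Lifshitz–Gilbert equation with application to large deviations, arXiv:2103.00926.
- [GJM25] B. Goldys, C. Jiao, C. Melcher, Pathwise solvability and bubbling in 2D stochastic Landau–Lifshitz–Gilbert equations, arXiv:2504.04107.
- [GLT16] B. Goldys, K.-N. Le, T. Tran, A finite element approximation for the stochastic Landau–Lifshitz–Gilbert equation, *J. Differential Equations* 260 (2016).
- [Hél90] F. Hélein, Régularité des applications faiblement harmoniques entre une surface et une sphère, *C. R. Acad. Sci. Paris* 311 (1990).
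- [Hoc18] A. Hocquet, Struwe-like solutions for the stochastic harmonic map flow, *J. Evol. Equ.* 18 (2018); arXiv:1611.01565.
- [HW15] M. Hairer, H. Weber, Large deviations for white-noise driven, nonlinear stochastic PDEs in two and three dimensions, *Ann. Fac. Sci. Toulouse Math.* 24 (2015).
- [KORV07] R. V. Kohn, F. Otto, M. G. Reznikoff, E. Vanden-Eijnden, Action minimization and sharp-interface limits for the stochastic Allen–Cahn equation, *Comm. Pure Appl. Math.* 60 (2007).
- [KOV89] C. Kipnis, S. Olla, S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, *Comm. Pure Appl. Math.* 42 (1989).
- [KRV05] R. V. Kohn, M. G. Reznikoff, E. Vanden-Eijnden, Magnetic elements at finite temperature and large deviation theory, *J. Nonlinear Sci.* 15 (2005).
- [LW02] F. Lin, C. Wang, Harmonic and quasi-harmonic spheres, Part III, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 19 (2002).
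- [Qin95] J. Qing, On singularities of the heat flow for harmonic maps from surfaces into spheres, *Comm. Anal. Geom.* 3 (1995).
- [SaU81] J. Sacks, K. Uhlenbeck, The existence of minimal immersions of 2-spheres, *Ann. of Math.* 113 (1981).
- [Str85] M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, *Comment. Math. Helv.* 60 (1985).
- [SU83] R. Schoen, K. Uhlenbeck, Boundary regularity and the Dirichlet problem for harmonic maps, *J. Differential Geom.* 18 (1983).
- [Top97] P. Topping, Rigidity in the harmonic map heat flow, *J. Differential Geom.* 45 (1997).
- [Top02] P. Topping, Reverse bubbling and nonuniqueness in the harmonic map flow, *Int. Math. Res. Not.* (2002).
- [Wen69] H. C. Wente, An existence theorem for surfaces of constant mean curvature, *J. Math. Anal. Appl.* 26 (1969).
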